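# A Freiheitssatz without local indicability: three torsion-free factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Magnus's Freiheitssatz for a one-relator product of arbitrary torsion-free groups can fail only if it already fails in a subgroup of Kurosh rank two containing the relator. This gives

- Gordon's conjecture (1983) for torsion-free groups: a free product of three nontrivial torsion-free groups is never the normal closure of one element;
- Levin's conjecture (1962) for all singular equations in one unknown that are neither alternating nor compositions.

## 0. Introduction

For $w\in G*\langle t\rangle$, the equation $w(t)=1$ is *solvable over* $G$ when the natural map $G\to(G*\langle t\rangle)/\langle\!\langle w\rangle\!\rangle$ is injective. The equation is *singular* if the exponent sum of $t$ is zero, and *exotic* if $w$ is conjugate into $G$.

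Levin's conjecture [Le62] predicts that every non-exotic equation over a torsion-free group is solvable. Equivalently, the following theorem should hold for all torsion-free groups.

**Brodskii–Howie–Short theorem** [B84], [How81], [Sh81]. *Locally indicable groups $C$ and $D$ embed in $(C*D)/\langle\!\langle w\rangle\!\rangle$, unless $w$ is conjugate into one of them.*

Chen and Lodha [CL25] extended this to left-orderable groups. Klyachko and Mikheenko added a third factor.

**Klyachko–Mikheenko theorem** [KM22]. *Let $C$ and $D$ be locally indicable, and let all nonsingular systems of equations be solvable over $K*\mathbb Z$. If the image of $w\in C*D*K$ in $C*D$ is not conjugate into a factor, then $C*K$ and $D*K$ embed in $(C*D*K)/\langle\!\langle w\rangle\!\rangle$.*

According to the recent preprint [OAI26], nonsingular systems are solvable over every group. This removes the hypothesis on $K$, but leaves the singular case of Levin's conjecture open. For arbitrary torsion-free coefficients, the following is known about short relators.

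**Edjvet–Howie theorem** [EH21]. *Torsion-free groups $C$ and $D$ embed in $(C*D)/\langle\!\langle c_1d_1\cdots c_kd_k\rangle\!\rangle$ if $c_i\in C\setminus\{1\}$, $d_i\in D\setminus\{1\}$ and $1\le k\le4$.*

We prove a Freiheitssatz that needs neither an ordering of the factors nor a bound on the length.

**Freiheitssatz.** *Let $A,B,C$ be torsion-free groups and $w\in A*B*C$. Suppose that none of the images of $w$ in $A*B$, $A*C$, $B*C$ is a proper power or is conjugate into a factor. Then $A*B$, $A*C$ and $B*C$ embed in $(A*B*C)/\langle\!\langle w\rangle\!\rangle$.*

With no hypothesis on the relator, we obtain the following.

**Theorem on factors.** *In any one-relator quotient of a free product of torsion-free groups, all factors but at most two embed. In particular, a free product of three nontrivial torsion-free groups is not the normal closure of one element.*

Gordon [Go83, Conjecture 9.5] conjectured the last assertion for all nontrivial groups. It is known for cyclic factors [How02] and for left-orderable ones [CL25].

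Call an equation $w(t)=1$

- *alternating* if the letters $t$ and $t^{-1}$ alternate in the cyclically reduced form of $w$;
- a *composition* if $w$ is conjugate to $v(u(t))$, where the cyclically reduced word $v$ and the reduced word $u$ each contain at least two letters $t^{\pm1}$.

**Theorem on equations.** *A singular non-exotic equation over a torsion-free group is solvable, unless it is alternating or a composition. Moreover, for all but $O(1.8^\ell)$ of the $\binom{\ell}{\ell/2}$ sequences $\varepsilon\in\{\pm1\}^\ell$ with zero sum, every cyclically reduced equation $g_1t^{\varepsilon_1}\cdots g_\ell t^{\varepsilon_\ell}=1$ over every torsion-free group is solvable.*

Levin's conjecture itself remains open: its alternating case is equivalent to the whole conjecture.

All three results follow from the main theorem, stated in Section 2 and proved in Section 4. Section 3 contains the key lemma, and Section 5 a probabilistic fact that it needs. We do not use [OAI26].

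The special role of rank two is modelled on the theory of negative immersions of Louder and Wilton [LW22]. We use pictures and bridge moves as in [How89], and the notion of density from Nash-Williams's theorem on forests [NW64]. Section 5 is a variant of Levitt's lower bound for cost [Lev95], proved by mass transport [BLPS99].

## 1. Bad decompositions

From now on, $F=G_1*\dots*G_n$ is a free product of torsion-free groups. Since a relator involves finitely many factors, finiteness of $n$ is no restriction. An element or subgroup of $F$ is *elliptic* if it is conjugate into some $G_i$.

A *bad decomposition* of $w\in F$ consists of

- a subgroup $P*Q\subseteq F$, where $P$ is elliptic and $Q$ is elliptic or cyclic, and
- a conjugate $v=p_1q_1\cdots p_kq_k$ of $w$, where $k\ge1$, $p_i\in P\setminus\{1\}$ and $q_i\in Q\setminus\{1\}$,

such that $P$ or $Q$ does not embed in $(P*Q)/\langle\!\langle v\rangle\!\rangle$.

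The requirement that $P$ and $Q$ generate their free product is automatic:

> **(1)** *If $P$ is elliptic, $Q$ is elliptic or cyclic, and $\langle P,Q\rangle$ is not elliptic, then $\langle P,Q\rangle=P*Q$.*

For elliptic $Q$, this holds because two different vertex stabilisers in the Bass–Serre tree generate their free product. Suppose that $P\subseteq G_1$ and $Q=\langle q\rangle$. Write $q=gq'g'$, where $g,g'\in G_1$ and the normal form of $q'\ne1$ neither begins nor ends in $G_1$. Since there is no torsion, all nonzero powers of $q'$ have the same properties. Hence $\langle G_1,q\rangle=G_1*\langle q'\rangle=G_1*\langle q\rangle$.

We need three known facts about $H=(P*\langle q\rangle_\infty)/\langle\!\langle v\rangle\!\rangle$, where $P$ is torsion-free.

- If the exponent sum of $q$ in $v$ is $\pm1$, then $P\to H$ is injective (Klyachko [K93]).
- Under the same assumption, $H$ is torsion-free (Forester–Rourke [FoR05]).
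- If $P\to H$ is surjective, then $v$ is conjugate to $pq^{\pm1}$ with $p\in P$ (Cohen–Rourke [CR01]).

**Proposition.** *In any bad decomposition, $k\ge5$. If $P$ is conjugate into $G_i$, then the image of $w$ in $F/\langle\!\langle G_i\rangle\!\rangle$ is elliptic or a proper power.*

**Proof.** The first assertion is the Edjvet–Howie theorem. The second is clear if $Q$ is elliptic. If $Q=\langle q\rangle$, then the image of $v$ equals the image of $q^e$, where $e$ is the exponent sum of $q$ in $v$. So it suffices to exclude $e=\pm1$.

If $e=\pm1$, then $P$ embeds in $H$, and therefore $Q$ does not. Since $H$ is torsion-free, $q=1$ in $H$. Thus $P\to H$ is surjective, and the Cohen–Rourke theorem gives $k=1$, a contradiction. ∎

Levin's conjecture says exactly that bad decompositions do not exist. A positive answer to the following weaker question would remove the words "a proper power" from the Freiheitssatz above.

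**Question.** Let $w(t)=1$ be a nonsingular equation over a torsion-free group, with $w$ not conjugate to a power of $t$. Does it have a solution of infinite order in some overgroup?

## 2. Main result

Let $w\in F$ be cyclically reduced and non-elliptic. A *Magnus subgroup* is the free product of all the factors except one, where the omitted factor occurs in $w$.

**Main theorem.** *If some Magnus subgroup does not embed in $F/\langle\!\langle w\rangle\!\rangle$, then $w$ is not a proper power, and $w$ has a bad decomposition.*

The Freiheitssatz of the introduction follows at once from this theorem and the Proposition.

**Deduction of the theorem on factors.** If $w$ is elliptic, all factors but at most one embed. If $w$ is non-elliptic, every factor lies in a Magnus subgroup, so all factors embed when $w$ is a proper power or has no bad decomposition.

In the remaining case, the Proposition allows us to kill one factor so that $w$ becomes elliptic or a proper power. By the cases just considered, all but at most one of the other factors embed in the resulting quotient of $F/\langle\!\langle w\rangle\!\rangle$. ∎

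**Deduction of the theorem on equations.** We use Magnus's rewriting [Mag30]. Put $G_i=t^{1-i}Gt^{i-1}$. After conjugation, a singular non-exotic word $w$ becomes a cyclically reduced element of $F=G_1*\dots*G_n$ that involves both $G_1$ and $G_n$, with $n\ge2$.

Suppose that $G_1*\dots*G_{n-1}$ and $G_2*\dots*G_n$ embed in $F/\langle\!\langle w\rangle\!\rangle$. Then we can form the HNN extension along the shift isomorphism between them, and its stable letter solves the equation.

Otherwise $w$ has a bad decomposition. Conjugating in $G*\langle t\rangle$, we may assume that $P\subseteq G$. Then $w$ is conjugate to

$$a_1u^{-1}b_1u\cdots a_ku^{-1}b_ku\qquad\text{or}\qquad a_1u^{n_1}\cdots a_ku^{n_k},$$

where $k\ge5$, $a_i,b_i\in G\setminus\{1\}$, $n_i\ne0$ and $u\notin G$. In the second form, $u$ has exponent sum zero. If $u$ contains only one letter $t^{\pm1}$, we have the first form and the equation is alternating. In all other cases it is a composition.

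It remains to count the sign sequences of such words. Write $u=gu'g'$, where $g,g'\in G$ and $u'$ begins and ends with $t^{\pm1}$. In the second form, write $u'=UVU^{-1}$ without cancellation, with $V$ cyclically reduced. The cyclic sign sequence of $w$ is then a concatenation of three kinds of blocks: the sign sequences of $V$, of $V^{-1}$, and of the formal word $U^{-1}U$. The first form is covered by taking $U=u'$ and $V$ empty.

Let $|\cdot|$ count letters $t^{\pm1}$, and regard $U$ as empty if it does not occur. Each nonempty block has length at least two, and each of $U^{\pm1}$, $V^{\pm1}$ occurs at least twice if nonempty. So there are at most $3+\ell/2-|U|-|V|$ nonempty blocks. For given $|U|$ and $|V|$, the number of sequences is therefore at most

$$\ell\cdot2^{|U|+|V|}\cdot3^{3+\ell/2-|U|-|V|}\le27\,\ell\cdot3^{\ell/2}.$$

Summing over $|U|$ and $|V|$ gives $O(1.8^\ell)$. ∎

## 3. Key lemma

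We first state a fact proved in Section 5. Let a countable torsion-free group $G$ act on a graph $\Lambda$, freely on the vertices and with finitely many vertex orbits. Let $M$ be a nonempty set of vertices lying in pairwise different orbits. For $\omega\subseteq G$, let $\Lambda_\omega$ be the graph obtained by collapsing each set $gM$, $g\in\omega$, to a point. Write $c(\Lambda)$ and $c(\Lambda_G)$ for the numbers of orbits of finite components.

Give the elements of $G$ independent *times*, uniformly distributed in $[0,1]$. Write $\Lambda_{<g}$ for $\Lambda_\omega$ when $\omega$ is the set of elements earlier than $g$, and define $\Lambda_{\le g}$ similarly.

**Gluing theorem.** *If $b$ is the number of components of $\Lambda_{<1}$ that meet $M$, then $\mathbb E(b-1)\ge c(\Lambda)-c(\Lambda_G)$.*

### Partitions of the relator

Let $X$ consist of a point $X_0$ joined by edges $e_i$ to the base points of spaces $X_i=K(G_i,1)$, $1\le i\le n$. Put $G_0=\{1\}$.

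Write $w=w_0^d$, where $w_0=g_1\cdots g_l$ is not a proper power and $g_\nu\in G_{i_\nu}$. Represent $w_0$ by the loop $\prod_\nu e_{i_\nu}g_\nu e_{i_\nu}^{-1}$. Divide its domain circle into $2l$ *positions* alternating with $2l$ *corners*:

- a position of *type* $i\ge1$ is a segment mapped homeomorphically onto $e_i$;
- a corner of *type* $i\ge0$ is a segment mapped to a loop in $X_i$, and is labelled by the corresponding element of $G_i$.

A *partition* means a partition $\mathcal P$ of the positions into classes, each consisting of positions of one type. Identify the positions of each class, compatibly with their maps to $X$. The circle becomes a graph, in which the corners form a subgraph $\Gamma_{\mathcal P}$ containing all the vertices. Attach a disc along each closed path in $\Gamma_{\mathcal P}$ with trivial label, and call the result $Z_{\mathcal P}$.

This is a graph of spaces. Its edges are the classes, and its vertices correspond to the components of $\Gamma_{\mathcal P}$. Each vertex group is the group of labels of closed paths at a point of the component. Call a component *trivial* if this group is trivial, and put

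$$r(\mathcal P)=\#\{\text{classes}\}-\#\{\text{trivial components}\}.$$

The group $J_{\mathcal P}=\pi_1(Z_{\mathcal P})$ is a free product of $r(\mathcal P)+1$ groups, each a nontrivial vertex group or an infinite cyclic group. The natural homomorphism $J_{\mathcal P}\to F$ maps the vertex groups injectively to elliptic subgroups.

The circle gives a loop $\widetilde w_0$ in $Z_{\mathcal P}$ that crosses each class $I$ exactly $|I|$ times. It is cyclically reduced in the graph of groups, because its image in $X$ is cyclically reduced.

> **(2)** *The partition into singletons has $r=0$. Every other partition has $r\ge1$.*

The first claim is clear. Suppose that $r(\mathcal P)\le0$. Since $w_0$ is non-elliptic, all vertex groups must be trivial and $J_{\mathcal P}$ must be infinite cyclic. The underlying graph is covered by a reduced loop, so it is a cycle. The loop goes round it only once, since $w_0$ is not a proper power. Hence all classes are singletons.

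### Pictures

Assume that some Magnus subgroup does not embed. Then there is a map $f$ from a disc with $N\ge1$ holes to $X$, transverse to the midpoints of the edges $e_i$, such that

- the boundary of each hole is mapped as the loop $w_0^{\pm d}$;
- the outer boundary is mapped to a non-contractible loop that avoids the midpoint of $e_\iota$, for some factor $G_\iota$ occurring in $w$.

Choose $\iota$ and $f$ with $N$ minimal, and renumber so that $\iota=1$. A *picture* is any such map with these values of $N$ and $\iota$.

> **(3)** *A simple closed curve surrounding at least one hole has non-contractible image. If it does not surround all the holes, its image meets the midpoint of $e_1$.*

Indeed, a curve surrounding all the holes is homotopic to the outer boundary. If any other curve violated (3), we could decrease $N$ by refilling its interior or by restricting $f$ to its interior.

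The points on the holes that map to midpoints are called *ports*. Each hole has $d$ ports for each position. An *arc* is a component of the preimage of a midpoint that joins two ports. Every port of type 1 is an end of an arc.

The holes and arcs form a plane graph. This graph is connected: otherwise some boundary curve of a thin neighbourhood of a component would contradict (3). We call its bounded complementary regions *faces*. Thus

$$N-\#\{\text{arcs}\}+\#\{\text{faces}\}=1.$$

Each face is a disc without holes, and no preimage of a midpoint leads from it to the outer boundary. So its boundary consists of arcs and of corners of a single type $i\ge0$, the *type* of the face. The product of the labels along this boundary is trivial in $G_i$.

No arc joins two ports with the same position. Such an arc would join two oppositely oriented holes, and a curve surrounding just these holes and the arc would have contractible image.

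Suppose that two arcs of the same type lie on the boundary of a face, and that the two parts of the boundary between them have trivial labels. A *bridge move* is a homotopy of $f$ that replaces these arcs by two arcs running along those two parts. The result is again a picture. The face splits into two faces of its type. The other faces of this type do not change, because an arc of type $i$ has type $i$ on one side and type 0 on the other.

### The greedy sequence

Let $M$ be a set of at least two classes of one type in some partition. Its *density* in a picture is

$$\frac{\#\{\text{arcs joining two different classes of }M\}}{|M|-1}.$$

Let $\mathcal P_0$ be the partition into singletons, and let $\mathfrak D_0$ be the set of all pictures. Given $\mathcal P_{j-1}$ and $\mathfrak D_{j-1}$, let $m_j$ be the largest density of a set of classes of $\mathcal P_{j-1}$ in a picture from $\mathfrak D_{j-1}$. Only finitely many values are possible, so the maximum is attained. Choose a set $M_j$ attaining it, and

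- obtain $\mathcal P_j$ by uniting the classes of $M_j$;
- let $\mathfrak D_j$ consist of the pictures from $\mathfrak D_{j-1}$ in which $M_j$ has density $m_j$.

The process stops at $\mathcal P_s$, when no set of positive density is left. Put $r_j=r(\mathcal P_j)$.

We have $m_1\ge m_2\ge\dots\ge m_s$. Indeed, if $M_{j+1}$ does not contain the newly formed class, then it was a candidate at step $j$. If it does, replace that class by the members of $M_j$. This gives a candidate at step $j$ whose density is a weighted mean of $m_j$ and $m_{j+1}$ with positive weights.

Fix a picture in $\mathfrak D_s$. The *level* of an arc is the least $j$ for which its ends lie in one class of $\mathcal P_j$. All levels lie between $1$ and $s$. The *level* of a face is the largest level of its arcs. Put

$$\chi_j=N-\#\{\text{arcs of level}\le j\}+\#\{\text{faces of level}\le j\}.$$

Then $\chi_0=N$ and $\chi_s=1$.

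**Lemma.** *For $1\le j\le s$, we have $\chi_{j-1}-\chi_j\ge m_j(r_j-r_{j-1})$.*

**Proof.** Write $M=M_j$ and $m=m_j$, and let $\tau$ be the type of $M$. The number of arcs of level $j$ is $E=m(|M|-1)$. Every face of level $j$ has type $0$ or $\tau$.

For $i\in\{0,\tau\}$, let $\Phi_i$ be the number of faces of level $j$ and type $i$. Let $\Delta_i$ be the decrease in the number of trivial components of type $i$ on passing from $\mathcal P_{j-1}$ to $\mathcal P_j$. Then

$$\chi_{j-1}-\chi_j=E-\Phi_0-\Phi_\tau,\qquad r_j-r_{j-1}=\Delta_0+\Delta_\tau-(|M|-1).$$

So it suffices to prove, for each $i\in\{0,\tau\}$ separately, that

$$E-\Phi_i\ge m\Delta_i.\tag{4}$$

*Step 1: a bridge move on two arcs of level $j$ keeps a picture in $\mathfrak D_j$.* Such a move destroys no arc of a smaller level. Suppose that the new picture lies in $\mathfrak D_{h-1}$ for some $h<j$. The density of $M_h$ in it is at least $m_h$, and hence equals $m_h$ by maximality. So the picture lies in $\mathfrak D_h$, and neither new arc has level $h$.

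By induction this holds for all $h<j$. The ends of the new arcs lie in classes of $M$, so both have level $j$. Thus the density of $M$ is still $m$.

Apply such moves in faces of level $j$ and type $i$ for as long as possible. Each move increases $\Phi_i$, which cannot exceed $E$, and preserves $E$ and $\Delta_i$. It is therefore enough to prove (4) for a picture in $\mathfrak D_j$ that admits no such move.

*Step 2: a covering graph.* Let $G\subseteq G_i$ be generated by the labels of the corners of type $i$. Define a graph $\Lambda$ with vertices $(g,x)$, where $g\in G$ and $x$ is a vertex in a type $i$ component of $\Gamma_{\mathcal P_{j-1}}$. A corner from $x$ to $y$ with label $h$ gives edges from $(g,x)$ to $(gh,y)$.

The group $G$ acts freely on $\Lambda$ from the left. The stabilisers of components are the vertex groups, up to conjugacy. Since $G$ is torsion-free, the orbits of finite components correspond exactly to the trivial components of type $i$.

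Identify each class in $M$ with $(1,x)$, where $x$ is its end of type $i$. Then $\Lambda_G$ is the analogous graph for $\mathcal P_j$. The gluing theorem gives

$$\mathbb E(b-1)\ge\Delta_i.$$

*Step 3: counting arcs.* Let $a$ be an arc of level $j$ joining $x,y\in M$. Call it *useful at* $g$ if $gx$ and $gy$ lie in different components of $\Lambda_{<g}$. The probability $p_a$ of this event does not depend on $g$.

The components of $\Lambda_{<1}$ divide $M$ into $b$ blocks. By the maximality of $m$, a block $B$ spans at most $m(|B|-1)$ arcs of level $j$. Hence at least $m(b-1)$ arcs are useful at $1$, and

$$\sum_a p_a\ge m\Delta_i.\tag{5}$$

Now take a face of level $j$ and type $i$, and let $a_1,\dots,a_k$ be its arcs of level $j$ in cyclic order. Its label is trivial, so its boundary lifts to a closed path in $\Lambda_G$. This path consists of paths in $\Lambda$, joined by jumps inside sets $h_1M,\dots,h_kM$, one jump for each $a_\nu$.

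The elements $h_\nu$ are distinct, since otherwise a bridge move would be possible. If $h_\nu$ is the latest of them, the rest of the closed path connects the ends of the $\nu$-th jump in $\Lambda_{<h_\nu}$. So $a_\nu$ is not useful at $h_\nu$. Taking expectations gives

$$p_{a_1}+\dots+p_{a_k}\le k-1.$$

Each arc occurs at most once on the boundaries of the faces of type $i$. Therefore $\sum_a p_a\le E-\Phi_i$. Together with (5), this proves (4). ∎

## 4. Proof of the main theorem

We keep the notation of Section 3. For $0\le p<q\le s$, the Lemma and summation by parts give

$$\chi_p-\chi_q\ \ge\ m_q(r_q-r_p)+\sum_{j=p+1}^{q-1}(m_j-m_{j+1})(r_j-r_p)\ \ge\ m_{p+1}\min_{p<j\le q}(r_j-r_p).\tag{6}$$

Define the *degree* of a class of $\mathcal P_p$ as the number of ends of arcs of level greater than $p$ that belong to this class. Considering the set of all classes of type 1, we see that

> **(7)** *if every class of type 1 in $\mathcal P_p$ has degree at least $D>0$, then $p<s$ and $m_{p+1}>D/2$.*

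A singleton of type 1 has degree $dN$. Hence $s\ge1$ and $m_1>dN/2$. By (2) and (6),

$$N-1=\chi_0-\chi_s\ge m_1>dN/2.$$

Thus $d=1$, that is, $w=w_0$ is not a proper power.

Let $p$ be the **last** index with $r_p\le1$. If $p=0$, then (6) gives $N-1\ge2m_1>N$, which is absurd. So $p\ge1$ and $r_p=1$. Applying (6) before and after $p$, we obtain

- $N-\chi_p\ge m_1>N/2$, and hence $2\chi_p<N$;
- either $p=s$ and $\chi_p=1$, or $\chi_p\ge1+m_{p+1}$.

By the second statement and (7), some class $I$ of type 1 in $\mathcal P_p$ has degree less than $2\chi_p$. By the first, $I$ is not a singleton.

Let $S$ be the union of the holes (now filled in), thin bands around the arcs of level at most $p$, and the faces of level at most $p$. This is a planar surface of Euler characteristic $\chi_p$, so at least $\chi_p$ of its components are discs. One of these discs contains at most one port from $I$ that is an end of an arc of level greater than $p$.

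Put $Z=Z_{\mathcal P_p}$, $J=\pi_1(Z)$ and $\widetilde w=\widetilde w_0$. The chosen disc, with the interiors of its holes removed, maps to $Z$: the boundaries of holes go to $\widetilde w^{\pm1}$, the bands to classes, and the faces to the attached discs. Its boundary therefore gives a loop $z$ in $Z$ such that

- $z$ lies in the normal closure of $\widetilde w$ in $J$;
- $z$ crosses the edge $I$ at most once;
- $z\ne1$, because its image in $F$ is nontrivial by (3).

Since $r_p=1$, the decomposition of $J$ described in Section 3 has exactly two factors. There are two cases.

*The edge $I$ separates $Z$.* Then $J=P*Q$, where $P$ and $Q$ are the fundamental groups of the two sides. The loop $\widetilde w$ is a cyclically reduced word of length $|I|\ge2$ in this product. So both factors are nontrivial, and each is a vertex group or an infinite cyclic group. The loop $z$ crosses $I$ an even number of times, hence not at all. It is thus conjugate into $P$ or $Q$.

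*The edge $I$ does not separate $Z$.* Then $J=P*Q$, where $Q=\langle y\rangle$ corresponds to $I$, and $P$ is the fundamental group of the complement of the open edge $I$. Again $P$ is a vertex group or an infinite cyclic group. The cyclically reduced word $\widetilde w$ contains $|I|\ge2$ letters $y^{\pm1}$. It is not conjugate to a power of $y$, since $w$ is not a proper power. If $z$ crossed $I$ once, then $P\to J/\langle\!\langle\widetilde w\rangle\!\rangle$ would be surjective, contrary to the Cohen–Rourke theorem. So $z$ is conjugate into $P$.

In both cases, $\widetilde w$ is not conjugate into $P$ or $Q$, yet one of these groups does not embed in $(P*Q)/\langle\!\langle\widetilde w\rangle\!\rangle$. By Magnus's Freiheitssatz for free groups [Mag30], they are not both cyclic. We may thus assume that $P$ is a vertex group, so it maps injectively onto an elliptic subgroup of $F$.

The image of $Q$ in $F$ is nontrivial, because $w$ is non-elliptic. Since $F$ is torsion-free, $Q$ also maps injectively, onto an elliptic or cyclic subgroup. By (1), the map $J\to F$ is injective. Its image, together with a conjugate of the image of $\widetilde w$, is a bad decomposition of $w$. ∎

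## 5. Random orders and the gluing theorem

It remains to prove the theorem stated at the beginning of Section 3.

**Proof.** Call the components of $\Lambda$ *pieces*. We regard each component of any $\Lambda_\omega$ as a union of pieces. Give the finite pieces independent *ranks*, uniform in $[0,1]$ and independent of the times. Almost surely there are no ties.

The *leader* of a finite component of $\Lambda_\omega$ is its piece of highest rank. Infinite components have no leaders. A piece is *deposed at* $g$ if it is a leader in $\Lambda_{<g}$ but not in $\Lambda_{\le g}$. A piece can be deposed at most once.

*At most $b-1$ pieces are deposed at $1$.* At this moment $b$ components merge. If all of them are finite, one of their leaders survives. Otherwise they had at most $b-1$ leaders.

*Almost surely, a finite piece $C$ is deposed unless it is a leader in $\Lambda_G$.* Define a sequence starting with $K_0=C$. Given a finite $K_\nu$, consider the finitely many $g$ for which $gM$ meets $K_\nu$ but is not contained in it.

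- If there are none, then $K_\nu$ is a component of $\Lambda_G$, and we stop.
- Otherwise take the earliest such $g$. It is later than the elements used at previous steps, and $K_\nu$ is a component of $\Lambda_{<g}$. Let $K_{\nu+1}$ be the strictly larger component of $\Lambda_{\le g}$ containing it. We stop if $K_{\nu+1}$ is infinite.

If $C$ is never deposed, then every $K_\nu$ is finite and has leader $C$. The sequence does not depend on the ranks, and $K_\nu$ contains at least $\nu+1$ pieces. So the probability that the sequence is infinite and $C$ leads all its terms is zero. If the sequence ends, its last term is a component of $\Lambda_G$ led by $C$, as claimed.

Since $G$ is torsion-free and acts freely, finite pieces and finite components of $\Lambda_G$ have trivial stabilisers. In particular, the pieces of a finite component of $\Lambda_G$ lie in different orbits. Their probabilities of being its leader add up to one, and its leader is never deposed. If $\mathcal C$ is a set of representatives of the orbits of finite pieces, it follows that

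$$c(\Lambda)-c(\Lambda_G)=\sum_{C\in\mathcal C}\sum_{g\in G}\mathbb P(C\text{ is deposed at }g)=\sum_{C\in\mathcal C}\sum_{g\in G}\mathbb P(g^{-1}C\text{ is deposed at }1).$$

The second equality uses the $G$-invariance of the distribution of times and ranks. In the last sum, $g^{-1}C$ runs exactly once through all finite pieces. This sum is therefore the expected number of pieces deposed at $1$, which is at most $\mathbb E(b-1)$. ∎
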